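\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Horocycle orbits in every direction]{Horocycle orbits of a typical translation surface in every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On almost every translation surface, in any stratum of genus at least two or any orbit closure of rank at least two, the horocycle orbit in every direction equidistributes in its closure. The limit is the affine measure precisely when the direction lies outside an explicit countable set. This answers a question of Chaika and Lindsey for typical surfaces.
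\end{abstract}
\maketitle

\section{Introduction}

The group $G=SL_2(\R)$ acts on each stratum of unit area translation surfaces. Every orbit closure is an affine invariant submanifold $\M$ and carries a natural ergodic probability measure $\mu$ (\cite{EM,EMM}). For a component of a stratum, $\mu$ is the Masur--Veech measure. We write $r_\theta$ for rotation by $\theta$, and $H$ for the group of matrices $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, whose action is the horocycle flow. A surface $x$ is \emph{generic} for a probability measure $\nu$ if $\frac1T\int_0^Tf(h_sx)\,ds\to\nu(f)$ for all $f\in C_c(\M)$. A \emph{real Rel deformation} moves the cone points horizontally and keeps all absolute periods fixed. A \emph{hypersurface} of $\M$ will mean an affine invariant submanifold of complex codimension one. Our main result is the following.

\begin{theorem}\label{t:main}
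Let $\M$ be an affine invariant submanifold of rank at least two, for example a component of a stratum in genus at least two. For $\mu$-almost every $M$, every surface $x\in G\cdot M$ is generic for an $H$-ergodic probability measure with support $\overline{H\cdot x}$, and the following are equivalent:
\begin{enumerate}[(i)]
\item $x$ is generic for $\mu$.
\item $\overline{H\cdot x}=\M$.
\item $x$ has no horizontal saddle connection, and no real Rel deformation in $\M$ carries $x$ into a hypersurface.
\end{enumerate}
These conditions hold for $x=r_\theta M$ for all but countably many $\theta$.
\end{theorem}

The second clause of (iii) is often vacuous. In a stratum without marked points, a hypersurface has full rank, and so is a hyperelliptic locus by \cite{MiWr}. A dimension count shows that the involution has exactly two orbits on the zeros. So for almost every $M$ in genus two, or in a stratum with one zero or with at least five zeros, \emph{the horocycle orbit equidistributes with respect to Masur--Veech measure in every direction that contains no saddle connection}. This includes the minimal directions that are not uniquely ergodic.

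The convergence is uniform in the direction, in the following sense. Let $\Lambda(x)\subset\R^2$ consist of the holonomies of the saddle connections of $x$, together with the Rel displacements that carry $x$ into a hypersurface (Definition \ref{d:vectors}). For $T\ge1$ put
$$\ell(x,T)=\inf\{\max(|v_1|,T|v_2|):(v_1,v_2)\in\Lambda(x)\}.$$

\begin{theorem}\label{t:uniform}
Let $\M$ have rank at least two. For $\mu$-almost every $M$ and every $f\in C_c(\M)$,
$$\frac1T\int_0^Tf(h_sr_\theta M)\,ds\longrightarrow\mu(f)$$
along every sequence of pairs $(\theta,T)$ for which $\ell(r_\theta M,T)\to\infty$.
\end{theorem}

In particular, the limit measures in the countably many exceptional directions themselves converge to $\mu$. This is an analogue of Sarnak's theorem on long closed horocycles \cite{Sa}.

Chaika and Lindsey \cite{CL} proved that $\overline{Hr_\theta\cdot M}=\overline{G\cdot M}$ for every $M$ and almost every $\theta$, and asked for a characterization of the angles for which this holds. For lattice surfaces the answer is given by the theorem of Dani and Smillie \cite{DS}. Horocycle dynamics is also well understood on several other loci of rank one, notably the eigenform loci in genus two (\cite{BSW}; see also \cite{EMaMo,CWY}). In higher rank the flow is much less rigid. Chaika, Smillie and Weiss \cite{CSW} found in $\mathcal H(1,1)$ orbits that are generic for no measure, orbits that are generic for a measure whose support does not contain them, and orbit closures of non-integer Hausdorff dimension. Arana-Herrera \cite{AH} used polynomial mixing to show that the points which are not generic for $\mu$ have less than full Hausdorff dimension. Theorem \ref{t:main} says that a typical $G$-orbit contains no such points, apart from the obvious ones. Solan \cite{So} has recently announced a proof of a conjecture of Forni \cite{Fo} on geodesic push-forwards of $H$-invariant measures; we do not use this. We do not settle the question of Chaika and Lindsey for every individual surface, and our method does not apply in rank one.

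Both theorems rest on a large deviation estimate. Let $g_t=\operatorname{diag}(e^t,e^{-t})$.

\begin{theorem}\label{t:deviation}
Let $\M$ have rank at least two. There is $\delta>0$ with the following property. For every $f\in C_c^\infty(\M)$, every $\kappa>0$, and every compact $K\subset\M$ disjoint from the hypersurfaces, there is $C$ such that for all $t\ge0$
$$\mu\Big\{x\in K:\Big|\int_0^1f(g_th_sx)\,ds-\mu(f)\Big|>\kappa\Big\}\le Ce^{-(2+\delta)t}.$$
\end{theorem}

What matters is that the exponent exceeds $2$. At time $t$ a surface has about $e^{2t}$ distinguishable directions, so the bound can be summed over all of them. An $L^2$ estimate would give only the exponent $2$, even if $L^2_0(\mu)$ were tempered. The restriction to $K$ is also essential: in a stratum, the surfaces with a saddle connection shorter than $ce^{-t}$ already have measure comparable to $e^{-2t}$. We pass the exponent $2$ by Fourier analysis in period coordinates, using a trilinear estimate modelled on Roth's proof of his theorem on three-term progressions \cite{Ro}.

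\section{Background}

\subsection{Period coordinates and norms}

From now on $\M$ has rank at least two. We pass to a finite manifold cover of the stratum on which the cone points are labelled, and replace $\M$ by the connected manifold that is properly immersed onto a lift of it. The results quoted below hold in this setting. Our theorems descend because the map back to the stratum is proper and equivariant.

Let $\T\subset H^1(S,\Sigma;\R)$ be the flat real bundle whose complexification is tangent to the cone $\R_+\M$, and let $n$ be its fibre dimension. Period coordinates identify small open subsets of the cone with open sets of pairs $(a,b)\in\T_x\times\T_x\cong\R^n\times\R^n$. In these coordinates the cone over $\mu$ is Lebesgue measure, and
$$h_s(a,b)=(a+sb,b),\qquad g_t(a,b)=(e^ta,e^{-t}b).$$
Functions on $\M$ are extended to scale invariant functions on the cone.

Let $p$ be the projection to absolute cohomology. The bundle $p(\T)$ is symplectic (\cite{AEM}), and the \emph{rank} of $\M$ is $\frac12\dim p(\T)$. The flat bundle $\mathfrak R=\T\cap\ker p$ is trivial, so we regard it as a fixed vector space. A real Rel deformation is a straight path $x+(u\rho,0)$, $0\le u\le1$, with $\rho\in\mathfrak R$. It commutes with $H$, and it is defined on an open set containing all surfaces without horizontal saddle connections (\cite{MW2}).

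We use the continuous family of norms
$$\|v\|_x=\sup_\sigma\frac{|v(\sigma)|}{|\mathrm{hol}_x(\sigma)|}$$
of \cite{AGY} on $\T_x$ and on $\T_x\times\T_x$, where $\sigma$ runs over the saddle connections of $x$. On $\T_x^*$ we use the dual norm. For $v$ in $\T_x$ or $\T^*_x$, we write $\|v\|_{gx}$ for the norm of $v$ after transport by the affine map $x\to gx$. That map preserves the set of saddle connections, so
\begin{equation}\label{e:norm}
\|g\|^{-1}\|v\|_x\le\|v\|_{gx}\le\|g\|\,\|v\|_x.
\end{equation}
Let $|f|_k$ be the supremum, measured in these norms, of the derivatives of $f$ of order at most $k$ in period coordinates. As $G$ acts linearly, \eqref{e:norm} gives
\begin{equation}\label{e:Ck}
|f\circ g|_k\le\|g\|^{2k}|f|_k.
\end{equation}
The map $g_th_s$ sends the tangent vector $(-sv,v)$ to $(0,e^{-t}v)$. So in these directions we have the much better bound
\begin{equation}\label{e:stable}
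\big|\partial^k_{(-sv,v)}(f\circ g_th_s)(x)\big|\le(2\|v\|_x)^k|f|_k\qquad(t\ge0,\ 0\le s\le1).
\end{equation}

\subsection{Dynamical preliminaries}

Let $P=\{g_th_s\}$. We have $g_th_s=h_{se^{2t}}g_t$. By the Mautner phenomenon, a $P$-ergodic probability measure is ergodic for the flow $g_t$.

Let $X$, $U$, $\hat U$ be the derivatives along $g_t$, $h_s$ and the transpose of $h_s$. The Casimir operator is $\Omega=X^2+2X+4U\hat U$. It acts by $\sigma^2-1$ on the complementary series of parameter $\sigma\in(0,1)$, whose matrix coefficients decay like $\|g\|^{\sigma-1}$.

A \emph{test function} is a smooth real function on $\M$ that is constant outside a compact set. We write $\Sob_m(f)$ for the largest supremum norm of a derivative of $f$ by at most $m$ of the operators $X,U,\hat U$. For a bounded function $\psi$ on $[0,1]$ put
$$A_t^\psi f(x)=\int_0^1f(g_th_sx)\psi(s)\,ds,$$
and write $A_t$ when $\psi=1$.

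\subsection{Results from the literature}

\subsubsection{Avila--Gou\"ezel}

\begin{theorem}[\cite{AG,Ra}]\label{t:AG}
There is $\sigma_*\in(0,1)$ such that for each $\epsilon>0$ there are $\sigma_1,\dots,\sigma_k\in(0,\sigma_*]$, with $k\geq1$, and constants $m,C$ with the following property. If $f$ is a test function with $\mu(f)=0$, then $f^\flat=\prod_i(\Omega+1-\sigma_i^2)f$ satisfies
$$|\langle f^\flat\circ g,f^\flat\rangle|\le C\|g\|^{-1+\epsilon}\Sob_m(f)^2\qquad(g\in G).$$
\end{theorem}

Indeed, by \cite{AG} only finitely many complementary series with $\sigma>\epsilon/2$ occur in $L^2(\mu)$. The function $f^\flat$ is orthogonal to these and to the constants, so the bound on matrix coefficients in \cite{Ra} applies. We set
$$\gamma=(1-\sigma_*)/2,\qquad q=2/\gamma.$$
These two numbers do not depend on $\epsilon$.

\subsubsection{Eskin--Mirzakhani--Mohammadi}

\begin{theorem}[\cite{EM,EMM}]\label{t:EMM}
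There are finite unions $Z_1\subset Z_2\subset\cdots$ of proper affine invariant submanifolds of $\M$ such that any $P$-invariant probability measures $\nu_k$ with $\nu_k(Z_k)=0$ converge to $\mu$. For each $Z=Z_k$ there is a function $V:\M\to[1,\infty]$ such that:
\begin{enumerate}[(a)]
\item each set $\{V\le R\}$ has compact closure in $\M\setminus Z$;
\item $V(gx)\le CV(x)$, with $C$ uniform for $g$ in a compact set;
\item there is $B$ such that for each $\kappa>0$, $A_tV\le\kappa V+B$ for all large $t$;
\item on each compact subset of $\M$, $V\le C(1+\dist(\cdot,Z)^{-1})$.
\end{enumerate}
\end{theorem}

Here $Z_k$ is the union of the first $k$ of the countably many proper affine invariant submanifolds. The first assertion combines the classification of $P$-invariant measures with \cite[Theorem 2.3]{EMM}. Properties (a)--(c) are \cite[Proposition 2.13]{EMM}. That result is stated for circle averages, but it gives (c) because $g_th_s$ is a bounded left multiple of $g_tr_{-\arctan s}$. Property (d) comes from the formula in \cite[Proposition 10.1]{EMM}, in which the singular part is a sum of small negative powers of the distances to the nearby branches of $Z$.

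\subsubsection{Eskin--Filip--Wright}

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{EFW}, \cite{Fi}}]\label{t:EFW}
The algebraic hull of the cocycle on $\T$ is the group of all automorphisms that preserve the symplectic form and the plane $\operatorname{span}(a,b)$ and act as the identity on $\mathfrak R$. The bundle $p(\T)$ has no zero Lyapunov exponent. A stratum contains only finitely many affine invariant submanifolds of rank at least two.
\end{theorem}

Let $\N$ be a hypersurface. The absolute part of its tangent space is symplectic and has codimension at most one in $p(\T)$, so it is all of $p(\T)$. Hence $\M$ has finitely many hypersurfaces, and for each of them some $\rho_\N\in\mathfrak R$ is everywhere transverse to $\N$.

\subsubsection{Minsky--Weiss}

\begin{theorem}[\cite{MW1}]\label{t:MW}
For all $\kappa,r>0$ there is a compact $K\subset\M$ with the following property. Let $I$ be a bounded interval, and suppose that each saddle connection of $x$ has length at least $r$ on $h_sx$ for some $s\in I$. Then $|\{s\in I:h_sx\notin K\}|\le\kappa|I|$.
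\end{theorem}

\section{Large deviations for horocycle arcs}

This section proves Theorem \ref{t:deviation}, in five steps.

\begin{itemize}
\item[Step 1] Use Theorem \ref{t:AG} to obtain $L^2$ and $L^q$ bounds with exponent $2-2\epsilon$.
\item[Step 2] Show that every covector grows exponentially along most of the geodesics $g_th_sx$.
\item[Step 3] Deduce a bound for the average of $A_t^\psi F$ over a small piece of any complex hyperplane defined over $\R$. By Step 2 the hyperplane can be thickened to a set of measure much larger than $e^{-2t}$, and then Step 1 applies.
\item[Step 4] Bound $\int D^2W$ by $\|D\|_2^2$ times the largest hyperplane average of $W$, when $D$ and $W$ have the Fourier supports of averages over disjoint arcs.
\item[Step 5] Find such $D$ and $W\ge0$ that are both large on the set to be estimated. The factor $\|D\|_2^2$ supplies the exponent $2-2\epsilon$, and $W$ supplies a gain independent of $\epsilon$.
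\end{itemize}

\subsection{Step 1}

The use of the Casimir operator in the next proof goes back to \cite{Ra,Bu}.

\begin{lemma}\label{l:spectral}
Fix $\epsilon\in(0,\frac12]$ and $\psi\in C_c^\infty(0,1)$. There are $m,C$ such that for all $t\ge0$ and all test functions $f$ with $\mu(f)=0$ and $\Sob_m(f)\le1$,
\begin{align}
\|A_t^\psi f^\flat\|_2^2&\le Ce^{-2(1-\epsilon)t},\label{e:L2}\\
|A_t^\psi f(x)|&\le Ce^{-\gamma t}+C\int_0^te^{-\gamma(t-r)}|A_r^\psi f^\flat(x)|\,dr\qquad(x\in\M),\label{e:ode}\\
\|A_t^\psi f\|_q^q&\le Ce^{-2(1-\epsilon)t}.\label{e:Lq}
\end{align}
\end{lemma}

\begin{proof}
The left side of \eqref{e:L2} equals $\iint\psi(s)\psi(s')\langle f^\flat\circ h_{(s-s')e^{2t}},f^\flat\rangle\,ds\,ds'$, so \eqref{e:L2} follows from Theorem \ref{t:AG}.

For any test function $F$ we have $A_t^\psi XF=\partial_tA_t^\psi F$, and integration by parts gives $A_t^\psi UF=-e^{-2t}A_t^{\psi'}F$. Therefore
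$$A_t^\psi\Omega F=(\partial_t^2+2\partial_t)A_t^\psi F-4e^{-2t}A_t^{\psi'}\hat UF.$$
Iterating, we see that $y(t)=A_t^\psi f(x)$ satisfies
$$\prod_i(\partial_t^2+2\partial_t+1-\sigma_i^2)\,y=A_t^\psi f^\flat(x)+O(e^{-2t}).$$
The initial data at $t=0$ are bounded, and the characteristic roots $-1\pm\sigma_i$ are at most $-2\gamma$. Variation of constants gives \eqref{e:ode}.

Since $f^\flat$ is bounded, \eqref{e:L2} implies $\|A_r^\psi f^\flat\|_q\le Ce^{-\gamma(1-\epsilon)r}$. Inserting this in \eqref{e:ode} gives \eqref{e:Lq}.
\end{proof}

\begin{lemma}\label{l:smooth}
For $\psi\in C_c^\infty(0,1)$ and each $m$, we have $\Sob_m(A_t^\psi f)\le C\Sob_m(f)$ uniformly in $t\ge0$.
\end{lemma}

\begin{proof}
For $Y$ in the Lie algebra write $\mathrm{Ad}(h_s)Y=\alpha_1U+\alpha_2X+\alpha_3\hat U$, where the $\alpha_i$ are polynomials in $s$. Then
$$YA_t^\psi f=-A_t^{(\alpha_1\psi)'}f+A_t^{\alpha_2\psi}Xf+e^{-2t}A_t^{\alpha_3\psi}\hat Uf,$$
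and the lemma follows by induction.
\end{proof}

\subsection{Step 2}

This step adapts Furstenberg's method, as used in \cite{EM,CE}. Let $\mathbb P$ be the projectivization of $\T^*$. The function
$$\upsilon(x,\eta)=\log(\|\eta\|_{g_1x}/\|\eta\|_x)$$
on $\mathbb P$ is bounded and continuous, and
\begin{equation}\label{e:cocycle}
\int_0^\tau\upsilon(g_t(x,\eta))\,dt=\log\frac{\|\eta\|_{g_\tau x}}{\|\eta\|_x}+O(1).
\end{equation}

\begin{lemma}\label{l:positive}
If $\hat\nu$ is a $P$-invariant probability measure on $\mathbb P$ that projects to $\mu$, then $\hat\nu(\upsilon)>0$.
\end{lemma}

\begin{proof}
Suppose that $\hat\nu(\upsilon)\le0$. We may assume that $\hat\nu$ is ergodic for $P$, and hence for $g_t$. Define the subspace
$$L(x)=\Big\{\eta\in\T_x^*:\limsup_{t\to\infty}\tfrac1t\log\|\eta\|_{g_th_sx}\le0\text{ for almost every }s\in\R\Big\}.$$
By Birkhoff's theorem, $H$-invariance and Fubini's theorem, $\eta\in L(x)$ for $\hat\nu$-almost every $(x,\eta)$. So $L(x)\ne0$ for $\mu$-almost every $x$.

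Given $g\in G$, for all but at most one $s$ we can write $h_sg=lh_{s'}$, with $l$ lower triangular and $s'$ a M\"obius function of $s$. As $g_tlg_{-t}$ stays bounded, $L$ is a measurable $G$-invariant subbundle. Its fibres are therefore invariant under the algebraic hull.

Write $\T=\T^0\oplus\T^1$, where $\T^0=\operatorname{span}(a,b)$ and $\T^1\supset\mathfrak R$ is its symplectic complement. Let $E_0$ and $E_1$ be the annihilators of $\T^1$ and of $\T^0\oplus\mathfrak R$. The rank is at least two, so $E_1\ne0$. By Theorem \ref{t:EFW}, both $E_0$ and $E_1$ have a positive Lyapunov exponent.

If some $\eta\in L$ is nonzero on $\mathfrak R$, then applying the unipotent subgroup $\operatorname{Hom}(\T^1/\mathfrak R,\mathfrak R)$ of the hull to $\eta$ shows that $L\supset E_1$. Otherwise $L\subset E_0\oplus E_1$. The summands are non-isomorphic irreducible representations of the hull, so $L$ contains one of them. In either case $L$ has a positive exponent. This contradicts the definition of $L$, because $\mu$ is $H$-invariant.
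\end{proof}

\begin{proposition}\label{p:expansion}
There are $c\in(0,1)$, $C$, and a pair $Z,V$ as in Theorem \ref{t:EMM}, such that for all $x\in\M$, all nonzero $\eta\in\T_x^*$ and all $t\ge0$,
$$\big|\{s\in[0,1]:\|\eta\|_{g_th_sx}\le e^{ct}\|\eta\|_x\}\big|\le Ce^{-ct}V(x).$$
\end{proposition}

\begin{proof}
For some $k$, every $P$-invariant probability measure $\hat\nu$ on $\mathbb P$ with no mass over $Z_k$ has $\hat\nu(\upsilon)\ge1/k$. Indeed, the projections of a sequence of counterexamples would converge to $\mu$, and a limit of the sequence would contradict Lemma \ref{l:positive}. Put $Z=Z_k$ and $c_0=1/(2k)$.

For a large integer $N=e^{2\tau}$, let $Q$ be the operator that averages over the $N$ elements $g_\tau h_{j/N}=h_jg_\tau$, $0\le j<N$. By Theorem \ref{t:EMM}(b),(c), after increasing $B$ we have $QV\le\frac18V+B$ for all large $N$. Put $\lambda_j=\|\eta\|_{h_jg_\tau x}/\|\eta\|_x$, so that $|\log\lambda_j|\le2\tau$. We claim that, for large $N$,
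\begin{equation}\label{e:drift}
\frac1N\sum_j\log\lambda_j\ge c_0\tau\qquad\text{whenever }V(x)\le100B/c_0.
\end{equation}
Otherwise take counterexamples with $\tau\to\infty$, and form the measures $\frac1\tau\int_0^\tau\!\int_0^1\delta_{g_th_s(x,\eta)}\,ds\,dt$. They give $V$ a bounded integral. So any limit $\hat\nu$ is a $P$-invariant probability measure with no mass over $Z$. By \eqref{e:norm} and \eqref{e:cocycle} it has $\hat\nu(\upsilon)\le c_0$, a contradiction.

Fix such an $N$. Put $\epsilon_0=c_0/8$, $\alpha=\epsilon_0/\tau$ and $\epsilon_1=c_0\epsilon_0/(8B)$, and define
$$\Psi(x,\eta)=\|\eta\|_x^{-\alpha}(1+\epsilon_1V(x)).$$
Always $\lambda_j^{-\alpha}\le1+3\epsilon_0\le2$, and so
$$\|\eta\|_x^\alpha\,Q\Psi(x,\eta)\le\frac1N\sum_j\lambda_j^{-\alpha}+\frac{\epsilon_1V(x)}4+\frac{c_0\epsilon_0}4.$$
If $V(x)\le100B/c_0$, then \eqref{e:drift} and the inequality $e^{-u}\le1-u+u^2$ bound the first term by $1-c_0\epsilon_0/2$. Otherwise $\epsilon_1V(x)\ge12\epsilon_0$, and we bound that term by $1+3\epsilon_0$. In both cases
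$$Q\Psi\le(1-c_0\epsilon_0/4)\Psi.$$
The operator $Q^i$ averages over the elements $g_{i\tau}h_{j/N^i}$, $0\le j<N^i$. Iterating and using \eqref{e:norm}, we get
$$\int_0^1\|\eta\|^{-\alpha}_{g_th_sx}\,ds\le Ce^{-c't}\|\eta\|_x^{-\alpha}V(x)$$
for some $c'>0$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Step 3}

Fix a smooth radial probability density $\omega$ supported in the unit ball of $\R^{2n-2}$.

\begin{definition}
For a unit vector $e\in\R^n$ and $\lambda\ge1$, let $\nu_{e,\lambda}$ be the probability measure on $e^\perp\times e^\perp\subset\R^{2n}$ with density $\omega_\lambda(y)=\lambda^{2n-2}\omega(\lambda y)$. For a continuous function $W$ on $\R^{2n}$ put
$$\Theta_\lambda(W)=\sup_{x_0,e}\int|W(x_0+y)|\,d\nu_{e,\lambda}(y).$$
A \emph{cutoff} is a smooth function $0\le\chi\le1$ with compact support in a period chart of $\R_+\M$, such that $\supp\chi$ misses the cones over the hypersurfaces.
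\end{definition}

\begin{proposition}\label{p:hyperplane}
Let $c_1=c/(2q)$. Fix a cutoff $\chi$, a compact set $K_0\subset\M$, and $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$. There are $m,C$ such that the following holds for all $\lambda\ge1$ and $t\ge0$. If $F\ge0$ is smooth and supported in $K_0$, with $\Sob_m(F)\le1$ and $|F|_1\le\lambda$, then
$$\Theta_\lambda(\chi A_t^\psi F)\le\mu(F)+C\lambda^ne^{-c_1t}.$$
\end{proposition}

\begin{proof}
Fix $x_0$ and $e$, and let $\eta$ be the covector $v\mapsto e\cdot v$. For $z\in\R^2$ put
$$J(z)=\int(\chi A_t^\psi F)\big(x_0+(z_1e,z_2e)+y\big)\,d\nu_{e,\lambda}(y).$$
We must bound $J(0)$.

Choose a smooth inner product on $\T$. For fixed $s$, let $N_s(x)$ be the length of $\eta$ at $g_th_sx$ for this inner product. Where $F(g_th_sx)\ne0$, it is comparable to $\|\eta\|_{g_th_sx}$. Let $\vartheta_s=\vartheta(e^{-ct}N_s)$, where $\vartheta:\R_+\to[0,1]$ is smooth, vanishes on $[0,c''/2]$ and equals $1$ on $[c'',\infty)$. Here $c''>0$ is a small constant. Split $J=J'+J''$ by inserting $\vartheta_s$ and $1-\vartheta_s$ into the integral over $s$. Both parts are nonnegative.

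\emph{The part $J''$.} By Proposition \ref{p:expansion} and Theorem \ref{t:EMM}(d), a point $x\in\supp\chi$ contributes at most $C\min\{1,e^{-ct}(1+\dist(x,Z)^{-1})\}$. Near $\supp\chi$, the set $Z$ lies in finitely many subspaces $\T'\times\T'$, where $\T'\subset\R^n$ has codimension at least two. For each of them there is a unit vector orthogonal to both $\T'$ and $e$. Hence any translate of $\nu_{e,\lambda}$ gives mass $O(\lambda r)$ to the $r$-neighbourhood of $\T'\times\T'$. Taking $r=e^{-ct/2}$ gives
\begin{equation}\label{e:Jbad}
J''(0)\le C\lambda e^{-ct/2}.
\end{equation}

\emph{The part $J'$.} Fix $s$ and put $\Phi=\chi\,\vartheta_s\,(F\circ g_th_s)$. Among the vectors with $\eta(v)=1$, let $v(x)$ be the one that is shortest at $g_th_sx$. Its length there is $1/N_s$. Consider the vector fields $Y_1=(v,0)$ and $Y_2=(0,v)$.

The image of $\supp\Phi$ under $g_th_s$ lies in a fixed compact subset of the cone, which we cover by finitely many period charts. In these charts $g_th_s$ is locally linear and $\eta$ is locally constant. By compactness and homogeneity in $\eta$, the function $\log N_s$ has bounded derivative in these charts, and $v$ has $C^1$ norm $O(1/N_s)$. The push-forwards of $Y_1$ and $Y_2$ are $(e^tv,0)$ and $(se^tv,e^{-t}v)$. Divergence is invariant under linear maps, and $N_s\ge c''e^{ct}/2$ on $\supp\Phi$. So on $\supp\Phi$ we have
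$$|\operatorname{div}Y_i|+|Y_i\vartheta_s|+\lambda^{-1}|Y_i(F\circ g_th_s)|\le Ce^{(1-c)t}.$$
By \eqref{e:norm}, the Euclidean length of $Y_i$ in the original chart is also $O(e^t/N_s)=O(e^{(1-c)t})$.

Use $(z,y)$ as coordinates on $\R^{2n}$. Since $\eta(v)=1$, the $z$-component of $Y_i$ is the $i$-th basis vector. Therefore
$$\partial_{z_i}\int\Phi\,\omega_\lambda\,dy=\int\operatorname{div}(\Phi\,\omega_\lambda Y_i)\,dy.$$
The integrand is $O(\lambda^{2n-1}e^{(1-c)t})$ and vanishes unless $|y|\le1/\lambda$. Integrating over $s$ gives $|\nabla J'|\le C\lambda e^{(1-c)t}$. Together with \eqref{e:Jbad}, this yields
$$J(0)\le J(z)+C\lambda e^{-ct/2}\qquad\text{for }|z|\le e^{-(1-c/2)t}.$$

The average of $J$ over this disc is the integral of $\chi A_t^\psi F$ against a probability measure with density at most $C\lambda^{2n}e^{(2-c)t}$. Apply Jensen's inequality, and then \eqref{e:Lq} to $F-\mu(F)$ with $\epsilon=c/4$. The average is at most
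$$\mu(F)+C\big(\lambda^{2n}e^{(2-c)t}e^{-(2-c/2)t}\big)^{1/q}\le\mu(F)+C\lambda^ne^{-c_1t}.\qedhere$$
\end{proof}

\subsection{Step 4}

Let $(\eta,\zeta)$ be the frequency variables dual to $(a,b)$. Given $\lambda\ge1$, $R_0\ge2\lambda$ and an interval $I$, put
$$\Gamma(I)=\{(\eta,\zeta):|\eta|\le R_0,\ |\zeta-s\eta|\le\lambda\text{ for some }s\in I\}.$$

\begin{lemma}\label{l:trilinear}
Let $I_1,I_2\subset[0,1]$ be disjoint closed intervals. Suppose that $D,W\in L^2(\R^{2n})$ have Fourier transforms supported in $\Gamma(I_1)$ and $\Gamma(I_2)$ respectively. Then
$$\Big|\int D^2W\Big|\le C\log R_0\;\|D\|_2^2\;\Theta_\lambda(W),$$
where $C$ depends only on $n$ and $\dist(I_1,I_2)$.
\end{lemma}

\begin{proof}
Decompose $\{|\eta|\le R_0\}$ into the ball $|\eta|\le2\lambda$ and the shells $R/2\le|\eta|\le2R$, with $R=2^j\lambda$. Divide each shell into sectors of angle $\lambda/R$, centred at unit vectors $e$ that are separated by a constant multiple of $\lambda/R$. We count the ball as one sector with $R=\lambda$. Let $\varphi_{R,e}(\eta)$ be the usual smooth partition of unity for this decomposition. Each $\varphi_{R,e}$ is a bump function adapted to a box of length $O(R)$ along $e$ and width $O(\lambda)$ along $e^\perp$. Write $W=\sum W_{R,e}$, where $\widehat W_{R,e}=\varphi_{R,e}\widehat W$.

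On the support of $\widehat W_{R,e}$, the variable $\zeta$ lies in a box of the same shape. So $W_{R,e}=W*k$, where $\hat k$ is a bump function adapted to the product of two such boxes. In the coordinates $(z,y)$ of Step 3, with $x_0=0$, we have $|k|\le C\bar k$ for
$$\bar k(z,y)=R^2\lambda^{2n-2}(1+R|z|+\lambda|y|)^{-2n-1}.$$
This function has bounded integral and satisfies $\bar k\le C\,\bar k*\nu_{e,\lambda}$. Hence
\begin{equation}\label{e:sup}
\|W_{R,e}\|_\infty\le C\,\Theta_\lambda(W).
\end{equation}

Now express $\int D^2W_{R,e}$ as an integral over triples of frequencies $(\eta_i,\zeta_i)$ with sum zero, the third belonging to $W_{R,e}$. For each contributing triple there are $s_1,s_2\in I_1$ and $s_3\in I_2$ with
$$\eta_1+\eta_2+\eta_3=0,\qquad|s_1\eta_1+s_2\eta_2+s_3\eta_3|\le3\lambda.$$
Eliminating $\eta_2$ gives $|(s_3-s_2)\eta_3+(s_1-s_2)\eta_1|\le3\lambda$. Since $|s_3-s_2|$ is bounded below, $\eta_3$ is within $O(\lambda)$ of the line $\R\eta_1$. So this line makes an angle $O(\lambda/R)$ with $e$; for the ball, this condition is vacuous. The same holds for $\eta_2$.

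We may therefore replace both factors $D$ by the function $D_{R,e}$ obtained by restricting $\widehat D$ to this double cone. For fixed $R$ these double cones have bounded overlap. By \eqref{e:sup} and Plancherel's theorem,
$$\sum_e\Big|\int D^2W_{R,e}\Big|\le C\,\Theta_\lambda(W)\sum_e\|D_{R,e}\|_2^2\le C\,\Theta_\lambda(W)\|D\|_2^2.$$
There are $O(\log R_0)$ values of $R$.
\end{proof}

\subsection{Step 5}

\begin{proof}[Proof of Theorem \ref{t:deviation}]
Put
$$\beta=\frac{c_1}{2(3n+\gamma)},\qquad\epsilon=\frac{\gamma\beta}8,\qquad\delta=\frac{\gamma\beta}2.$$
These depend only on $\M$. Subtracting the mean and rescaling, we may assume that $f$ is a test function with $\mu(f)=0$ and $|f|\le1$. We may also assume that $t$ is large. Constants below may depend on $f$, $\kappa$ and $K$, but not on $t$.

Take $k\ge4/\kappa$. Choose smooth functions $0\le\psi_i\le1$, $1\le i\le k$, supported in disjoint closed intervals $I_i\subset(0,1)$ of length at most $1/k$, with $\int_0^1(1-\sum\psi_i)\le\kappa/4$. If $|A_tf(x)|>\kappa$, then $|A_t^{\psi_i}f(x)|>\kappa_1:=\kappa/(4k)$ for at least two indices $i$. We can cover $K$ by the interiors of finitely many sets $\{\chi=1\}$, with $\chi$ a cutoff. So, after renumbering, it suffices to bound the Lebesgue measure of
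$$E=\{x:\chi(x)=1,\ |A_t^{\psi_1}f(x)|>\kappa_1,\ |A_t^{\psi_2}f(x)|>\kappa_1\}.$$

\emph{The function $D$.} Let $D_r=\chi A_r^{\psi_1}f^\flat$. Since $f^\flat$ is bounded, \eqref{e:ode} gives constants $L,\kappa_2>0$ such that $\int_{t-L}^tD_r^2\,dr\ge\kappa_2$ on $E$. By \eqref{e:L2},
\begin{equation}\label{e:D}
\|D_r\|_2^2\le Ce^{-2(1-\epsilon)t}\qquad(t-L\le r\le t).
\end{equation}

\emph{The function $W$.} Let $t'=(1-\beta)t$. By Theorem \ref{t:MW}, there is $\chi_0\in C_c^\infty(\M)$, independent of $t$, with $0\le\chi_0\le1$ and $A_{t'}(1-\chi_0)\le\kappa_1/4$ on $\supp\chi$. Fix $\psi_0\in C_c^\infty(0,1)$ with integral one, and put
$$F=\chi_0\,(A_{\beta t}^{\psi_0}f)^2,\qquad W=\chi A_{t'}^{\psi_2}F\ \ge0.$$
Since $g_{\beta t}h_ug_{t'}h_s=g_th_{s+ue^{-2t'}}$, we have $A_{t'}^{\psi_2}A_{\beta t}^{\psi_0}f=A_t^{\psi_2}f+O(e^{-2t'})$. So $A_{t'}^{\psi_2}(\chi_0|A_{\beta t}^{\psi_0}f|)\ge\kappa_1/2$ on $E$. By Cauchy--Schwarz, $W\ge\kappa_1^2/4$ on $E$. Consequently
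\begin{equation}\label{e:E}
|E|\le C\int_{t-L}^t\Big(\int D_r^2W\Big)dr.
\end{equation}

By Lemma \ref{l:smooth}, each $\Sob_m(F)$ is bounded. By \eqref{e:Ck}, $|F|_j\le C_je^{2j\beta t}$ for all $j$. By \eqref{e:Lq}, $\mu(F)\le\|A^{\psi_0}_{\beta t}f\|_q^2\le Ce^{-\gamma\beta t}$. Set $\lambda=e^{3\beta t}$. Proposition \ref{p:hyperplane} and the choice of $\beta$ give
\begin{equation}\label{e:W}
\Theta_\lambda(W)\le Ce^{-\gamma\beta t}+Ce^{3n\beta t-c_1t/2}\le Ce^{-\gamma\beta t}.
\end{equation}

\emph{Fourier supports.} Set $R_0=e^{3t}$. The function $W$ is an integral over $s\in I_2$ of the functions $\Phi_s=\chi\cdot F\circ g_{t'}h_s$. By \eqref{e:Ck}, their derivatives of order $j$ are $O_j(e^{2jt})$. By \eqref{e:stable}, their derivatives of order $j$ along $(-sv,v)$, for $|v|=1$, are $O_j(e^{2j\beta t})$. Thus, for every $j$,
$$|\widehat\Phi_s(\eta,\zeta)|\le C_j\min\Big(\frac{e^{2t}}{|(\eta,\zeta)|},\ \frac{e^{2\beta t}}{|\zeta-s\eta|}\Big)^j.$$
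Outside $\Gamma(I_2)$, either $|(\eta,\zeta)|>R_0$, or $|(\eta,\zeta)|\le R_0$ and $|\zeta-s\eta|>\lambda$. Taking $j$ large, we see that the part of $\widehat W$ outside $\Gamma(I_2)$ has $L^1$ and $L^2$ norms $O(e^{-10t})$. The same argument applies to $D_r$ and $\Gamma(I_1)$.

Discarding these parts changes $\int D_r^2W$ and $\Theta_\lambda(W)$ by $O(e^{-10t})$, and does not increase $\|D_r\|_2$. Lemma \ref{l:trilinear} and \eqref{e:D}--\eqref{e:W} now give
$$|E|\le Ct\,e^{-2(1-\epsilon)t}e^{-\gamma\beta t}\le Ce^{-(2+\delta)t}.\qedhere$$
\end{proof}

\section{Horocycle orbits in every direction}

We now prove Theorems \ref{t:main} and \ref{t:uniform}. Theorem \ref{t:deviation} applies only in a compact set, while the geodesic in a given direction may diverge. We deal with this by organizing long horocycle arcs according to the vector that is responsible for the excursion.

\begin{definition}\label{d:vectors}
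For each hypersurface $\N$ fix $\rho_\N\in\mathfrak R$ transverse to $\N$. A vector $v\in\R^2$ is a \emph{Rel vector} of $x$ if, for some $\N$, the straight path $x+u(v_1\rho_\N,v_2\rho_\N)$, $0\le u\le1$, exists in $\M$ and ends on $\N$. We let $\Lambda(x)$ be the collection of Rel vectors and saddle connection holonomies of $x$, counted with multiplicity.
\end{definition}

We have $\Lambda(gx)=g\Lambda(x)$ for $g\in G$. Rescaling the $\rho_\N$ changes $\ell$ by a bounded factor, so it does not affect Theorem \ref{t:uniform}. For nonzero $w\in\R^2$, let $[w]\in G$ be the matrix with columns $w$ and $r_{\pi/2}w/|w|^2$, and put $M_w=[w]^{-1}M$.

The first lemma is a form of the Siegel--Veech formula \cite{Ve}.

\begin{lemma}\label{l:palm}
There is a finite $H$-invariant measure $\mu_1$ on $\M$ such that for all Borel $F\ge0$,
$$\int\sum_{w\in\Lambda(M)}F(w,M_w)\,d\mu(M)=\int_{\R^2}\int F(w,x)\,d\mu_1(x)\,dw.$$
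In particular, for almost every $M$, each bounded set contains only finitely many elements of $\Lambda(M)$.
\end{lemma}

\begin{proof}
Consider the space of surfaces in $\M$ equipped either with an oriented saddle connection, or with a nonconstant path as in Definition \ref{d:vectors} ending on a specified branch of $\N$. This space is a manifold, and by transversality its projection to $\M$ is a local diffeomorphism. So $\mu$ lifts to a smooth $G$-invariant measure on it.

The map recording the vector $w\in\R^2\setminus\{0\}$ is equivariant, and hence is a submersion. Dividing by $dw$ gives smooth measures on its fibres, and $G$ permutes these measures. Let $\mu_1$ be the projection to $\M$ of the measure on the fibre over $(1,0)$. It is $H$-invariant and satisfies the formula.

The saddle connections contribute finite mass, because the number of saddle connections of length at most $1$ is $\mu$-integrable (\cite{Ve,EMa}). A hypersurface $\N$ contributes a Rel translate of a constant multiple of its own affine measure. This is because the map $(y,v)\mapsto y-(v_1\rho_\N,v_2\rho_\N)$ is linear in period coordinates and preserves the area of the surface. So $\mu_1$ is finite.
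\end{proof}

The next lemma extends Theorem \ref{t:MW} to Rel vectors, by the linearization method of Dani and Margulis \cite{DM}.

\begin{lemma}\label{l:nondiv}
Let $\kappa>0$ and $R\ge1$. If the $\rho_\N$ are short enough, there is a compact set $K\subset\M$, disjoint from the hypersurfaces, such that:
\begin{enumerate}[(a)]
\item the number of $v\in\Lambda(x)$ with $|v|\le R$ is bounded for $x\in K$;
\item if $\ell(y,L)\ge1$, then $|\{s\in[0,L]:h_sy\notin K\}|\le\kappa L$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\ell(y,L)\ge1$, then each $v\in\Lambda(y)$ has $\max(|v|,|h_Lv|)\ge\frac12$. By Theorem \ref{t:MW} there is a compact set $K_1$ outside which any such arc spends time at most $\kappa L/2$. By the same theorem there is a compact set $K_2\supset K_1$ such that every horocycle arc meeting $K_1$ spends at least half its time in $K_2$.

Cover $K_2$ by finitely many period charts. In each, a hypersurface $\N$ lies in finitely many complex hyperplanes transverse to $\rho_\N$. So if the $\rho_\N$ are short enough, every $x\in K_2$ has at most $C_0$ vectors of length at most $R$, for some constant $C_0$.

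Let $\epsilon<\frac18$, and let $K$ be the set of surfaces in $K_1$ with no Rel vector shorter than $\epsilon$. By transversality, having such a vector is an open condition, and it holds on the hypersurfaces. So $K$ is compact, misses the hypersurfaces, and satisfies (a).

For (b), consider the Rel vectors $v$ of $y$ for which $|h_sv|<\epsilon$ and $h_sy\in K_1$ at some time $s\in[0,L]$. For each of them, $I_v=\{s\in[0,L]:|h_sv|\le\frac12\}$ is an interval on which $|h_sv|$ attains the value $\frac12$. Hence $|I_v||v_2|\ge\frac14$, and
$$|\{s:|h_sv|<\epsilon\}|\le2\epsilon/|v_2|\le8\epsilon|I_v|.$$
At least half of each $I_v$ is spent in $K_2$, so $\sum_v|I_v|\le2C_0L$. The time spent in $K_1\setminus K$ is therefore at most $16C_0\epsilon L$. This is less than $\kappa L/2$ when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniform}]
Fix $\kappa\in(0,1)$ and a test function $f$ with $\mu(f)=0$ and $|f|\le1$. Call $(\theta,T)$ \emph{bad} for $M$ if
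$$\Big|\frac1T\int_0^Tf(h_sr_\theta M)\,ds\Big|>10\kappa.$$
Countably many choices of $f$ and $\kappa$ suffice. So it is enough to show that, for almost every $M$, the quantity $\ell(r_\theta M,T)$ is bounded on the bad pairs.

Let $G_R=\{g\in G:\|g\|\le R\}$, where $R$ is large in terms of $\kappa$ alone. Apply Lemma \ref{l:nondiv} with $\kappa$ and $4R$ to obtain $K$. For integers $\tau\ge0$ put
$$B_\tau=\{x\in K:|A_\tau f(x)|\ge\kappa\},\qquad B_\tau^*=G_R\cdot B_\tau.$$
Approximating $\psi=1$ in $L^1$ and using Lemma \ref{l:smooth}, we see that the functions $A_\tau f$ are uniformly equicontinuous along $G$-orbits. So there is a compact neighbourhood $\mathcal O$ of the identity such that $|A_\tau f|>\kappa/2$ on $\mathcal O\cdot B_\tau$ for all $\tau$. Finitely many translates of $\mathcal O$ cover $G_{2R}$. Theorem \ref{t:deviation} therefore gives $\mu(G_{2R}\cdot B_\tau)\le Ce^{-(2+\delta)\tau}$.

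Now apply Lemma \ref{l:palm} to the indicator function of $\{1\le|w|\le2\}\times B_\tau^*$. The sum on the left vanishes outside $G_{2R}\cdot B_\tau$, and it is bounded by Lemma \ref{l:nondiv}(a). Hence
\begin{equation}\label{e:Bstar}
\mu(B_\tau^*)+\mu_1(B_\tau^*)\le Ce^{-(2+\delta)\tau}.
\end{equation}

Let $(\theta,T)$ be bad for $M$, with $\ell=\ell(r_\theta M,T)$ large. Define its \emph{level} to be the largest integer $\tau$ with $e^\tau\le\min(\ell,\sqrt{\kappa T})$. For fixed $M$ we have $\ell=O(T)$, so the level tends to infinity with $\ell$. We will show that the surfaces with a bad pair of level $\tau$ lie in a set of measure $O(e^{-\delta\tau})$. The Borel--Cantelli lemma then completes the proof.

Put $y=g_{-\tau}r_\theta M$ and $L=Te^{-2\tau}\ge1/\kappa$. Then $\ell(y,L)=e^{-\tau}\ell\ge1$. The average in the definition of a bad pair differs from $\frac1L\int_0^LA_\tau f(h_sy)\,ds$ by at most $2\kappa$. By Lemma \ref{l:nondiv}(b), the set
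$$S=\{s\in[0,L]:h_sy\in B_\tau\}$$
has measure at least $6\kappa L$. There are two cases.

\emph{Case 1: $\sqrt{\kappa T}<e^{\tau+1}$.} Then $L\le e^2/\kappa$. Let $\theta'$ be the multiple of $e^{-2\tau}$ closest to $\theta\in[0,2\pi]$. The matrix $g_{-\tau}r_{\theta'-\theta}g_\tau$ is bounded and $S$ is nonempty, so $g_{-\tau}r_{\theta'}M\in B_\tau^*$. There are $O(e^{2\tau})$ possible angles $\theta'$. By \eqref{e:Bstar}, such surfaces $M$ lie in a set of measure $O(e^{-\delta\tau})$.

\emph{Case 2: $\ell<e^{\tau+1}$.} Choose $v\in\Lambda(y)$ with $1\le\max(|v_1|,L|v_2|)\le3$, and put $\alpha(s)=v_1+sv_2$. On $[0,L]$ we have $|\alpha|\le6$, and $|\alpha|\ge\kappa/4$ outside a set of measure at most $\kappa L$. Removing that set from $S$ leaves a set $S'$ with $|S'|\ge5\kappa L$. For $s\in S'$ the matrix
$$l_s=\begin{pmatrix}1/\alpha(s)&0\\-v_2&\alpha(s)\end{pmatrix}$$
lies in $G_R$ and sends $h_sv$ to $(1,0)$.

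Let $w=r_{-\theta}g_\tau v\in\Lambda(M)$. Then $|w|^2=e^{2\tau}v_1^2+e^{-2\tau}v_2^2$, so $|w|\le5e^\tau$. The matrix $l_sh_sg_{-\tau}r_\theta[w]$ fixes $(1,0)$, so it equals $h_{u(s)}$ for some $u(s)$. Computing its second column gives
$$u(s)=\frac{se^{2\tau}v_1-e^{-2\tau}v_2}{|w|^2\,\alpha(s)},\qquad u'(s)=\frac1{\alpha(s)^2}.$$
Thus $u$ is injective, $|u(S')|\ge|S'|/36$, and $|u|\le8Le^\tau/(\kappa|w|)$ on $S'$. Moreover $h_{u(s)}M_w=l_sh_sy\in B_\tau^*$ for $s\in S'$. So the maximal function
$$\mathsf m_\tau(x)=\sup_{r>0}\frac1{2r}\big|\{u\in[-r,r]:h_ux\in B_\tau^*\}\big|$$
satisfies $\mathsf m_\tau(M_w)\ge c_\kappa|w|e^{-\tau}$, for a constant $c_\kappa>0$. This condition no longer involves $\theta$ or $T$.

By Lemma \ref{l:palm} and the maximal ergodic theorem for $\mu_1$, the set of surfaces $M$ having such a vector $w$ has measure at most
$$\int_{|w|\le5e^\tau}\mu_1\{\mathsf m_\tau\ge c_\kappa|w|e^{-\tau}\}\,dw\le C\mu_1(B_\tau^*)\int_{|w|\le5e^\tau}\frac{e^\tau}{|w|}\,dw\le Ce^{2\tau}\mu_1(B_\tau^*).$$
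By \eqref{e:Bstar} this is $O(e^{-\delta\tau})$.
\end{proof}

\begin{lemma}\label{l:notdense}
For every $x\in\M$, condition (ii) of Theorem \ref{t:main} implies condition (iii).
\end{lemma}

\begin{proof}
The surfaces with a horizontal saddle connection form a $\mu$-null set. Those with one of at most a given length form a closed $H$-invariant set. So if $x$ has a horizontal saddle connection, then $\overline{H\cdot x}$ is null.

Suppose instead that the real Rel deformation by $\rho$ carries $x$ into a hypersurface $\N$. It then carries all of $H\cdot x$ into $\N$. By continuity, every point of $\overline{H\cdot x}$ either has a horizontal saddle connection or is carried into $\N$ by this deformation. Again $\overline{H\cdot x}$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Call a point \emph{regular} if it is generic for an $H$-ergodic probability measure and lies in its support. The support is then the orbit closure. Upper triangular matrices normalize $H$, so they preserve the set of regular points and the set of points generic for $\mu$. By ergodic decomposition, $\mu_1$-almost every point is regular.

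By Theorem \ref{t:uniform} and Lemma \ref{l:palm}, almost every $M$ has the following properties. It satisfies the conclusion of Theorem \ref{t:uniform}; the collection $\Lambda(M)$ is locally finite and does not contain $0$; and $M_w$ is regular for every $w\in\Lambda(M)$. Fix such an $M$, and let $x=gM$ with $g\in Pr_\theta$.

Suppose that $\Lambda(x)$ contains no horizontal vector. Then neither does $\Lambda(r_\theta M)$, and local finiteness gives $\ell(r_\theta M,T)\to\infty$ as $T\to\infty$. So $r_\theta M$ is generic for $\mu$, and hence so is $x$. Thus $x$ is regular and satisfies (i) and (ii). By Lemma \ref{l:notdense} it also satisfies (iii).

Suppose instead that $gw$ is horizontal for some $w\in\Lambda(M)$. This happens for only countably many $\theta$. Condition (iii) fails, so (ii) fails by Lemma \ref{l:notdense}, and then (i) fails as well. Finally, $g[w]$ is upper triangular, so $x=g[w]M_w$ is regular.
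\end{proof}

\end{document}
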